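\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbf{R}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\newcommand\mm{\mathfrak{m}}
\newcommand\cR{\mathcal{R}}
\newcommand\ep{\epsilon}
\newcommand\sG{{}^*\Gamma}

\title{Almost uniform exponential growth for CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We bound from below the growth rates of subgroups of an arbitrary CAT(0) group. If a finite set of elements of length at most $L$ generates a subgroup which is not virtually abelian, then its growth rate is at least $1+1/E(L)$, where $E(L)$ is a fixed tower of exponentials applied to $\log^*L$. Thus $E$ grows more slowly than every iterate of the logarithm. There is no assumption on dimension, rank or cell structure. The bound comes from a trichotomy between invariant flats, short free semigroups and spectral gap. For closed nonpositively curved manifolds, it holds for the spectral gap itself.
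\end{abstract}

\maketitle

\section{Introduction}

For a finite subset $S$ of a group, let $S^m$ be the set of products of at most $m$ elements of $S\cup S^{-1}$. The \emph{growth rate} of $S$ is
\[\omega(S)=\lim_{m\to\infty}|S^m|^{1/m}.\]
A group has \emph{uniform exponential growth} if the growth rates of its finite generating sets are bounded away from $1$.

Wilson \cite{Wi} answered a question of Gromov by showing that exponential growth need not be uniform. Sauer and Schesler \cite{SS} recently found that it is not uniform in Thompson's group $V$, which acts properly on an infinite dimensional CAT(0) cube complex. They ask whether there is an example of finite virtual cohomological dimension.

Uniformity holds for linear groups \cite{EMO} and in pinched negative curvature \cite{BCG,BF}. In nonpositive curvature, Kar and Sageev \cite{KS} proved it for groups acting freely on CAT(0) square complexes. Gupta, Jankiewicz and Ng \cite{GJN} treated more general actions on square complexes, and cube complexes with isolated flats. Abbott, Ng and Spriano \cite{ANS} treated many hierarchically hyperbolic groups. These arguments rely on matrices, hyperplanes or hyperbolic spaces. For a general CAT(0) group, Adams and Ballmann \cite{AB} showed that amenable subgroups are virtually abelian, so $\omega(S)>1$ for all other finitely generated subgroups. We know of no earlier estimate for $\omega(S)$ in this generality. Even the existence of an element of infinite order in each infinite subgroup is a recent theorem \cite{HIJKW}.

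In this paper we show that growth in every CAT(0) group is uniform up to a function of $\log^*$. Write $\exp^{(j)}$ for the $j$-th iterate of $t\mapsto 2^t$, let $\log^*t$ be the least $j\ge0$ with $t\le\exp^{(j)}(1)$, and put
\[E_j(t)=\exp^{(j)}(\log^*t).\]
For a finite set $S$ of isometries, let $L(S)=\inf_x\max_{s\in S}d(x,sx)$.

\begin{theorem}\label{Main}
Let $\Gamma$ act properly and cocompactly by isometries on a proper CAT(0) space $X$. There is an integer $j$ such that every finite $S\subset\Gamma$ satisfies one of the following.
\begin{enumerate}
\item The group $\langle S\rangle$ is virtually abelian, and so stabilizes a flat.
\item Two elements of $S^j$ freely generate a free semigroup, and $\langle S\rangle$ has a commensurated free abelian subgroup $A$ such that the action on $A\otimes\Q$ has infinite image.
\item Every unit vector $\xi\in\ell^2(\Gamma)$ satisfies $\max_{s\in S}\|s\xi-\xi\|\ge 1/E_j(L(S))$.
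\end{enumerate}
\end{theorem}

The second case occurs in the groups of Leary and Minasyan \cite{LM}.

\begin{corollary}\label{Growth}
There is $j$ such that $\omega(S)\ge 1+1/E_j(L(S))$ whenever $\langle S\rangle$ is not virtually abelian. In particular, for any fixed number of logarithms and all large $L$, every such $S$ with $L(S)\le L$ satisfies
\[\omega(S)\ge1+\frac1{\log\log\cdots\log L}.\]
\end{corollary}

\begin{corollary}\label{Manifold}
If $X$ is a Hadamard manifold, then the spectral gap {\rm(3)} holds whenever $\langle S\rangle$ is not virtually abelian.
\end{corollary}

Our bound does tend to $1$, so we do not settle whether CAT(0) groups of exponential growth have uniform exponential growth. The loss comes from one combinatorial step; see Remark \ref{Loss}.

The proof is a Zassenhaus argument for almost invariant vectors. We show that a few independent samples from any finitely supported measure on $\Gamma$ determine, equivariantly, a finite set which fresh samples reproduce to an appreciable extent (Proposition \ref{Repro}). This lets us smooth an almost invariant vector until its motion is nearly finite dimensional. Commutators then move the new vector less than the generators moved the old one, and a descent follows. Commutator estimates play a similar role in the proof of Breuillard's height gap theorem in \cite{CHL}, and barycenters were applied to growth in \cite{BCG}. Reproducibility is modelled on global stability in learning theory \cite{BLM}.

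\section{Cones and towers}

We fix $\Gamma$ and $X$ as in Theorem \ref{Main}, with $\Gamma$ infinite, and a point $x_0\in X$. Put $\Gamma_R=\{g: d(x_0,gx_0)\le R\}$ and $d_p=d(\cdot,p)$. Let $n$ be the largest dimension of a flat in $X$. Our general reference is \cite{BH}. We use the following known facts.

\begin{enumerate}
\item[(F1)] There is $e$ such that each virtually solvable subgroup of $\Gamma$ has a free abelian normal subgroup of rank at most $n$ and index at most $e$. This combines the solvable subgroup theorem, the bound on finite subgroups and Bieberbach's theorem. By properness and cocompactness, there is also $\ep_1>0$ such that the elements moving any one point less than $\ep_1$ generate a finite group.
\item[(F2)] Asymptotic cones of $X$ have geometric dimension at most $n$. (This dimension drops by at least one on passing to a space of directions.) In such a cone, $n+2$ open convex sets have a common point if every $n+1$ of them do \cite[Theorem C, Proposition 5.3]{Kl}.
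\item[(F3)] The barycenter $c$ of a measure $\nu$, which minimizes $\int d_p^2\,d\nu(p)$, satisfies Jensen's inequality and is $1$-Lipschitz for the $L^1$ Wasserstein distance. The inductive mean $\hat c$ of $N$ independent samples lies in their convex hull and satisfies $\mathbf E\,d(\hat c,c)^2\le\frac1N\int d(c,p)^2d\nu(p)$ \cite[Sections 4 and 6]{St}.
\item[(F4)] For a convex Lipschitz function $f$, the map taking $x$ to the minimizer of $f+d_x^2$ is $1$-Lipschitz \cite[Section 2.2]{Ba}. Moving a fixed distance toward $p$, and stopping if $p$ is reached, is a special case.
\item[(F5)] Given $k,\Lambda$ and $\eta>0$, there is $C$ such that each $\Lambda$-Lipschitz map $[0,1]^k\to\R^k$ whose image has measure at least $\eta$ is $C$-bi-Lipschitz on a closed set of measure at least $1/C$ \cite{Jo}.
\end{enumerate}

Our arguments by contradiction take place in an ultrapower with respect to a nonprincipal ultrafilter on $\mathbf N$. An object is \emph{internal} if it is given by a sequence of ordinary objects, and \emph{standard} if the sequence is constant. Ordinary theorems apply to internal objects term by term. We write $a=O(b)$ if $|a|/b$ has a standard bound, and $a=o(b)$ or $a\ll b$ if $a/b$ is infinitesimal. An internal set of infinitesimals has infinitesimal supremum, so such estimates are automatically uniform over internal families. An internal statement which holds for every standard $\eta>0$ also holds for some infinitesimal $\eta>0$.

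For a point $y$ and an infinite number $r$, the points at distance $O(r)$ from $y$, with the standard part of $d/r$ as distance, give an asymptotic cone $Z(y,r)$. If $d(t,y)\gg r$, then $t$ defines an ideal point of this cone. Its Busemann function $b_t$ is the standard part of $(d_t-d_t(y))/r$. Since $d_t$ is convex and its derivative at $x$ toward $u$ is $-\cos\angle_x(t,u)$, we have the following.

\begin{observation}\label{Angles}
Let $d(t,y),d(t',y)\gg r$.
\begin{enumerate}
\item If $\angle_x(t,t')\le\pi/2+o(1)$ whenever $d(x,y)=O(r)$, then $b_t$ does not increase along rays toward $t'$. In particular $\angle_y(t,t')\le\pi/2$ in the cone.
\item If $u$ represents a point of the cone other than $y$ and $b_t(u)\le0$, then $\angle_x(t,u)\le\pi/2+o(1)$ whenever $d(x,y)=o(r)$.
\end{enumerate}
\end{observation}

\begin{definition}
A finite family in a CAT(1) space is \emph{balanced} if no point is at distance less than $\pi/2$ from all its members. A \emph{tower} of height $1$ is a single point, its \emph{apex}. A tower of height $m+1$ consists of an apex $v$ and finitely many towers of height $m$, whose apices form a balanced family and whose points all lie within $\pi/2$ of $v$.
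\end{definition}

\begin{lemma}\label{Tower}
A CAT(1) space containing a tower of height $m$ has geometric dimension at least $m-1$. Hence towers in the space of directions of $Z(y,r)$ at $y$ have height at most $n$.
\end{lemma}

\begin{proof}
Let $v$ be the apex and $m\ge2$. Delete subtowers until every balanced family in the tower is minimal. Let $b$ belong to one of these families, and choose $u$ at distance less than $\pi/2$ from all its other members. Then $d(u,v)<\pi$, and by comparison each point of $(v,u]$ is at distance less than $\pi/2$ from those members. If $d(v,b)<\pi/2$, a point of $[v,u]$ near $v$ would contradict balance. So all other points of the tower are at distance exactly $\pi/2$ from $v$.

Project them to the space of directions at $v$. By comparison, pairs at distance at most $\pi/2$ remain so. By the first variation formula, balanced families remain balanced. We obtain a tower of height $m-1$, and conclude by induction.
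\end{proof}

\section{The parallel set of an abelian subgroup}

Let $A\le\Gamma$ be free abelian of rank $k$. It acts cocompactly by translations on a $k$-flat. The union of the flats parallel to this one splits as $\R^k\times W$, and the commensurator of $A$ preserves this union and its splitting. We obtain a homomorphism $\beta$ from the commensurator to $\operatorname{Isom}(\R^k)$, which maps $A$ isomorphically onto a lattice of translations. Its linear part $\alpha$ is the conjugation action on $A\otimes\Q$.

We use these maps to study subgroups of the ultrapower $\sG$. For $T\subset\sG$, let $\langle T\rangle$ be the abstract subgroup generated by $T$. If $T$ is internal, let $\langle T\rangle^*$ be the internal subgroup it generates.

\begin{lemma}\label{VA}
A locally virtually nilpotent subgroup of $\sG$ has a torsion-free abelian normal subgroup of index at most $e$. If $T$ is internal and $\langle T\rangle$ is virtually abelian, then so is $\langle T\rangle^*$.
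\end{lemma}

\begin{proof}
A finitely generated virtually nilpotent subgroup is finitely presented, so it lies in an ultraproduct of virtually nilpotent subgroups of $\Gamma$. Now (F1) gives the first claim for finitely generated groups, and the general case follows by compactness.

For the second claim, let $V_0$ be a maximal abelian subgroup of finite index in $V=\langle T\rangle$. Only finitely many subgroups lie between $V_0$ and $V$. Hence $V_0=V\cap D$, where $D$ is the centralizer in $\sG$ of a finite subset of $V_0$. The $V$-orbit of $D$ in $\sG/D$ is finite and $T$-invariant, so $D\cap\langle T\rangle^*$ has finite index in $\langle T\rangle^*$. Its Schreier generators lie in $V_0$, so it is abelian.
\end{proof}

Call a group \emph{tame} if it has a finite series of characteristic subgroups whose factors are abelian or locally finite. By Lemma \ref{VA} and Zorn's lemma, each $G\le\sG$ has a maximal normal virtually abelian subgroup $V$. The next proof adapts the classical argument that the Fitting subgroup of a solvable group contains its centralizer.

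\begin{lemma}\label{Fitting}
There is an internal free abelian group $A$, generated internally by finitely many elements of $V$ and commensurated by $G$, such that $|V\cap\ker\beta|\le e$ and $N\cap\ker\alpha\le V$ for every tame normal subgroup $N$ of $G$.
\end{lemma}

\begin{proof}
Choose a finite $T\subset V$ for which $\langle T\rangle^*$ has largest rank, and let $A\le\langle T\rangle^*$ be given by (F1). For each finite $T'$ with $T\subset T'\subset V$, the index of $A$ in $\langle T'\rangle^*$ is internally finite. So $G$ commensurates $A$, and each element of $V$ has a possibly nonstandard positive power in $A$. By (F1), $V\cap\ker\beta$ is then a torsion group, and by Lemma \ref{VA} its order is at most $e$.

Intersect the series for $N$ with $\ker\alpha$, and let $M$ be a term whose predecessor lies in $V$. If $M_0\le M$ is finitely generated, then $M_0\to\beta(M_0)\times M_0/(M_0\cap V)$ has finite kernel and virtually abelian image. By Lemma \ref{VA}, $M$ is virtually abelian. Then $MV$ is virtually nilpotent by Fitting's theorem, hence virtually abelian, and so $M\le V$.
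\end{proof}

\begin{proposition}\label{Law}
There is a word $w$ such that a subgroup of $\sG$ is tame if and only if it satisfies the law $w=1$.
\end{proposition}

\begin{proof}
In characteristic zero, a linear group of degree at most $n$ without nonabelian free subgroups has a solvable subgroup whose index and derived length are bounded in terms of $n$ (Tits, Jordan, Zassenhaus; see \cite[Chapters 3 and 10]{We}). If $G$ is tame, this applies to $\alpha(G)$, and Lemma \ref{Fitting} gives $|G\cap\ker\beta|\le e$. So $G$ has a subgroup of index at most $q$ and derived length at most $l$, with $q$ and $l$ independent of $G$.

By the Oates--Powell theorem \cite{OP}, the locally finite variety generated by $\operatorname{Sym}(q)$ is defined by one word $v$. Let $w$ be the $l$-th derived word evaluated on $2^l$ copies of $v$ in disjoint variables. It is a law in $G$. Conversely, the values of $v$ in any group form a conjugation invariant set. If $w$ is a law, they therefore generate a solvable characteristic subgroup, and the quotient is locally finite.
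\end{proof}

We call a set \emph{lawless} if $w$ is nontrivial on some tuple of its elements. For sets $T,T'$, we write $[T,T']$ for the set of commutators $g^{-1}h^{-1}gh$ with $g\in T$ and $h\in T'$.

\begin{lemma}\label{Escape}
There is $\ell$ such that the following hold for each finite lawless $T\subset\Gamma$.
\begin{enumerate}
\item The set $[T^\ell,T^\ell]^\ell$ is lawless.
\item Let $I\subset\Gamma$ be finite, and suppose that any $K$ elements of $T^{\ell K}$ include two, $g$ and $h$, with $g^{-1}h\in I$. Then $\{gag^{-1}:g\in T^\ell,\ a\in I\}^\ell$ is lawless.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is an internal counterexample with $\ell$ infinite. It suffices to show that $\langle T\rangle$ is tame. In case (1), $w$ is a law in its commutator subgroup, and we are done.

In case (2), $w$ is a law in the normal closure $N$ of $I$ in $G=\langle T\cup I\rangle$. Apply Lemma \ref{Fitting} to $G$. Let $U\subset T^m$ be internal, with $m$ standard. An internal subgroup of $\langle U\rangle^*$ containing $I\cap U^{2K}$ has index less than $K$, since otherwise $U^K$ would meet $K$ of its cosets.

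First take $U=T$. The Zariski closure of $\alpha(N)$ is internal and virtually solvable, so $\alpha(\langle T\rangle^*)$ is internally virtually solvable. By the bounds quoted above, it is virtually solvable as an abstract group. Next let $U$ be a finite subset of $\langle T\rangle\cap\ker\alpha$. Then $I\cap U^{2K}\subset N\cap\ker\alpha\subset V$. By Lemma \ref{VA} and (F1), $\langle U\rangle^*$ is virtually abelian, and hence so is $\langle T\rangle\cap\ker\alpha$. Thus $\langle T\rangle$ is virtually solvable, and so tame.
\end{proof}

\begin{lemma}\label{TameCase}
If $S$ is internal and $\langle S\rangle$ is tame, then $S$ internally satisfies {\rm(1)} or {\rm(2)} of Theorem \ref{Main}, with $j$ standard.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Fitting} to $G=\langle S\rangle$. Finite orders in $GL_k(\Q)$ are bounded. So if every element of $\alpha(G)$ has internally finite order, then $\alpha(G)$ is finite by Burnside's theorem, and Lemma \ref{VA} gives (1).

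Otherwise $\alpha(t)$ has infinite order for some $t\in G$. As it is rational and orthogonal, Kronecker's theorem gives an eigenvalue $\lambda$ which is not an algebraic integer. Choose a generator $a\in V$ of $A$ whose translation vector has nonzero component in the $\lambda$-eigenspace. Positive words in $t$ and $at$ of different lengths have different linear parts. If two distinct words of equal length had the same image under $\beta$, then $\lambda$ would be a root of a nonzero polynomial with coefficients in $\{0,\pm1\}$. This is impossible, so (2) holds.
\end{proof}

\section{Interior points and configurations that yield reproducible sets}

This section is devoted to the following statement.

\begin{proposition}[Reproducible sets]\label{Repro}
There is $j$ with the following property. For each $R\ge1$ and each probability measure $\mu$ on $\Gamma_R$, there are $N\le E_j(R)$ and a $\Gamma$-equivariant map $\cR$ from $\Gamma^N$ to the finite subsets of $\Gamma$, such that the function $\psi(g)=\mu^{\otimes N}\{z:g\in\cR(z)\}$ is supported in $\Gamma_{R+j}$ and
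\[0<\sum_g\psi(g)\le E_j(R)\sum_g\psi(g)^2.\]
\end{proposition}

The map $\cR$ may depend on $\mu$. Equivariance means that it has to find the position of $\mu$ from the sample.

\subsection{On measures on a line}

We begin with the problem of selecting a number reproducibly. The recursion below is adapted from the interior point algorithm of Bun, Nissim, Stemmer and Vadhan \cite{BNSV}.

\begin{lemma}[Interior point]\label{Interior}
For each $M$ there are $J\le\exp^{(2)}(2\log^*M+O(1))$ and a function $F:\{0,\dots,M\}^J\to\Z$, lying between the minimum and maximum of its arguments, such that for independent identically distributed arguments $F$ takes some value with probability at least $1/J$.
\end{lemma}

\begin{proof}
For $M\le4$, take $J=5$ and the first argument. In general, let $h(x,x')$ be the least $h\ge0$ with $\lfloor x/2^h\rfloor=\lfloor x'/2^h\rfloor$. Let $J',F'$ be given by induction for $\lfloor\log_2M\rfloor+1$, and put $J=3J'^3$. Apply $F'$ to the values of $h(\cdot,\cdot)$ on $J'$ disjoint pairs of arguments, call the result $h$, and let $x$ be a further argument. If $h=0$, put $F=x$. Otherwise some pair has value at least $h$, so the interval spanned by the arguments contains a multiple of $2^{h-1}$. Let $F$ be $x$ rounded up or down to a multiple of $2^{h-1}$ in that interval.

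Suppose that $h=h_0$ with probability at least $1/J'$. Then a single pair has value at most $h_0$ with probability at least $1/J'^2$, so some dyadic interval of length $2^{h_0}$ has mass at least $1/J'^2$. With probability at least $1/J'^3$, we have $h=h_0$ and $x$ lies in this interval. In that event $F$ takes one of three values.
\end{proof}

Put $\lambda(t)=\lfloor\log_2\max(1,t)\rfloor$.

\begin{lemma}[Choosing a scale]\label{Scale}
Let $x^0,\dots,x^J$ be independent points of a metric space with a common finitely supported law, whose support has diameter at most $2^M$. There are a point $c$ of the support and an integer $h\ge0$ such that:
\begin{enumerate}
\item with probability at least $1/(8J^3)$, we have $d(x^0,c)\le2^{h+1}$ and $h=F(h_1,\dots,h_J)$ for some $h_i$ with $|h_i-\lambda(d(x^0,x^i))|\le1$;
\item if $h\ge1$, then $d(x^0,x^1)\ge2^h/8$ with probability at least $1/(4J^2)$.
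\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=1/(4J^2)$. Let $\delta\ge1$ be least such that a closed $\delta$-ball about some point $c$ of the support has mass at least $\kappa$. Put $h_i=\lambda(d(c,x^i))$, and let $h$ be a most likely value of $F(h_1,\dots,h_J)$.

Fix $x^0$ in that ball. By minimality of $\delta$, with probability at least $1/J-2J\kappa=1/(2J)$ we have $F=h$ and all the numbers $\max(1,d(c,x^i))$ and $\max(1,d(x^0,x^i))$ are at least $\delta$. For each $i$ these two numbers then differ by a factor of at most $2$, and $\delta<2^{h+1}$. This proves (1).

Let $h\ge1$. Since $F\le\max h_i$, the points at distance at least $2^h$ from $c$ have mass at least $1/J^2$. Suppose that a ball of radius $2^h/8$ about a point of the support had mass greater than $1-\kappa$. It would meet both this set and the $\delta$-ball about $c$, giving $\delta\ge\frac34 2^h$. But minimality would give $\delta\le\max(1,2^h/8)$. This proves (2).
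\end{proof}

\subsection{Back to CAT(0) spaces}

Suppose that Proposition \ref{Repro} is false. Then there are internal $R$ and $\mu$ for which it fails for every standard $j$. The number $R$ is infinite, as otherwise $\cR(z)=z_1\Gamma_{2R}$ would do. From now on, sets, maps and measures are internal, and finite means internally finite.

A nonnegative number is \emph{moderate} if it is at most $E_j(R)$ for some standard $j$. It is \emph{appreciable} if its inverse is moderate, and \emph{negligible} otherwise. Moderate numbers are closed under sums, products and powers. The letter $\mm$ denotes a moderate number which may change at each occurrence. We fix an infinite moderate integer $N$.

\begin{definition}
A \emph{rule} $\cR$ assigns equivariantly to each $z\in\Gamma^{N_0}$ a finite set of tuples of points in the closed convex hull of the $z_ix_0$. Here $N_0$ and the length of the tuples are moderate, and we give $z$ the law $\mu^{\otimes N_0}$. The first entry $o$ of a tuple is its \emph{base point}.

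Let $Y$ be a nonempty finite set of points at mutual distances $\gg r$. For $y\in Y$, let $\nu_y$ be a probability measure on tuples with $d(o,y)=O(r)$. The family $(\nu_y)$ is \emph{accessible at scale $r$} if there is a rule with $\mathbf E|\cR(z)|\le\mm|Y|$ and, for each $y$, an event $\Omega_y$ of appreciable probability and a choice of a member of $\cR(z)$ for each $z\in\Omega_y$, whose conditional law is $\nu_y$.
\end{definition}

Several operations clearly preserve accessibility. We may keep an appreciable proportion of $Y$, move the points $y$ by $O(r)$, and condition the $\nu_y$ on events of appreciable probability. We may also \emph{guess}: apply to each tuple one of a moderate number of equivariant operations which stay in its convex hull. The choice may depend on $y$ and on the tuple, since the rule can list all the outcomes.

\begin{lemma}\label{Access}
Let $(\nu_y)$ be accessible. After discarding at most half of $Y$, the following hold.
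\begin{enumerate}
\item There are probability measures $\bar\nu_y\le2\nu_y$ such that every moderate power of $(\bar\nu_y)$ is accessible.
\item Let $u$ be an entry with $d(u,y)=O(r)$, and let $c_y$ be the barycenter of its law under $\bar\nu_y$. We can accessibly adjoin an entry $\hat c$ with $d(\hat c,c_y)=o(r)$, so that the old entries have law at most $4\nu_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be standard with $d(o,y)\le Cr$ throughout. The balls of radius $3Cr$ about the points of $Y$ are disjoint. By two uses of Markov's inequality, there is a moderate $K$ such that for half of the $y$, on at least half of $\Omega_y$, at most $K$ listed tuples are based in the ball about $y$. Condition on this event to obtain $\bar\nu_y$.

Now run the rule independently a moderate number of times. Consider each tuple of the first list for which every list has at most $K$ tuples based within $2Cr$ of its base point, and output all its combinations with one such tuple from each other list. This proves (1). For (2), take $N$ copies, keep the first, and adjoin the inductive mean of the $N$ entries $u$. By (F3), it lies within $N^{-1/4}r$ of $c_y$ with probability $1-o(1)$. Condition on this.
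\end{proof}

Let $\mathcal T_m$ be the rooted tree with $m$ levels in which each vertex above the last level has $n+2$ children; $\mathcal T_0$ is empty. A \emph{$(k,m)$-frame} is a tuple
\[(o;\ p_1,q_1,\dots,p_k,q_k;\ (t_v)_{v\in\mathcal T_m}).\]
Its entries other than $o$ are \emph{marks}. We say that $p_i$ and $q_i$ are \emph{linked} to all marks except each other, and that $t_v$ is linked to its descendants. The pairs $p_i,q_i$ play the role of strainers, as in \cite{LN}, and the $t_v$ record directions of branching. A group of entries is \emph{nearly independent} if its joint law is at most $\mm$ times a product of probability measures.

\begin{definition}
A \emph{$(k,m)$-system} is an accessible family of laws $\nu_y$ on $(k,m)$-frames, at an infinite scale $r=O(R)$, such that the following hold for all frames in the support of $\nu_y$ and all $x$ with $d(x,y)=O(r)$.
\begin{enumerate}
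\item[(S1)] Marks are at distance $\gg r$ from $y$, and linked marks subtend an angle at most $\pi/2+o(1)$ at $x$.
\item[(S2)] The marks $p_i$ of any two such frames subtend an angle $o(1)$ at $x$, and likewise for $q_i$.
\item[(S3)] The marks on the children of each vertex of $\mathcal T_m$ are nearly independent.
\item[(S4)] We have $d(o,y)=o(r)$, and $b_{p_i}+b_{q_i}\ge0$ on $Z(y,r)$.
\end{enumerate}
\end{definition}

We record three consequences. First, by (S2), changing the frame changes $d_{p_i}$ and $d_{q_i}$ by functions which are $o(1)$-Lipschitz at distance $O(r)$ from $y$. So $b_{p_i}$ and $b_{q_i}$ do not depend on the frame, in this cone or in any cone at a smaller scale based in this region.

Second, in such a cone let $P$ be the convex set on which every $b_{p_i}+b_{q_i}$ is minimal. By (S1) and Observation \ref{Angles}, moving toward $p_i$ or $q_i$ increases none of these sums and none of the $b_{t_v}$. So it preserves $P$. On $P$ it changes $b_{p_i}$ at rate $-1$ or $1$ respectively, and fixes the other $b_{p_l}$.

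Third, we may \emph{zoom}: if (S4) holds at scale $r$, it holds at the scale $\eta r$ for any sufficiently large infinitesimal $\eta$. Indeed, the errors in (S4) on the $r$-ball about $y$ are uniformly $o(r)$.

A $(0,0)$-system exists: take $r=R$, $Y=\{x_0\}$ and $o=z_1x_0$, and then use Lemma \ref{Access} to replace $y,o$ by $c_y,\hat c$. In any system the directions of $p_i,q_i$ at $y$ in the cone form a balanced pair. These pairs give a tower of height $k$, so $k\le n$. \emph{We fix the largest $k$ for which a $(k,0)$-system exists.}

Consider an accessible family whose tuples extend those of a $(k,0)$-system. Call a further entry \emph{transverse} if it satisfies (S1) when declared linked to all the $p_i$ and $q_i$.

\begin{lemma}[Independent means balanced]\label{Balanced}
Suppose that we are given a moderate number of nearly independent groups, each consisting of $n+2$ transverse entries. After discarding at most half of $Y$ and conditioning on events of probability at least $1/2$, each group $I$ satisfies $\max_{t\in I}b_t\ge0$ on $Z(y,r)$.
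\end{lemma}

\begin{proof}
Let $t$ be a transverse entry, let $\eta>0$ be standard, and choose points $x_y$ with $d(x_y,y)=O(r)$. We first claim that the average over $y$ of
\begin{equation}\label{Null}
\nu_y\{d_t(x_y)\le d_t(y)-\eta r\}
\end{equation}
is negligible. Otherwise, restrict $Y$ and condition on these events. Adjoin the point $u$ at distance $r$ from $o$ on $[o,t]$, and let $c=c_y$ and $\hat c$ be given by Lemma \ref{Access}. If $d(c,y)=o(r)$, then convexity of $d_t$ shows that $\angle_c(t,u)=o(1)$ and that $\angle_c(t,x_y)$ is less than $\pi/2$ by a standard amount. Then $\angle_c(u,x_y)<\pi/2$ for every value of $u$, which is impossible at a barycenter. So $c\ne y$ in the cone.

By transversality and Jensen's inequality, $b_{p_i}$ and $b_{q_i}$ are nonpositive at $c$. By (S4) they vanish on $[y,c]$. Replace $y$ by the midpoint of $[y,c]$, put $p_{k+1}=o$ and $q_{k+1}=\hat c$, and take the midpoint of $[o,\hat c]$ as base point. After zooming, Observation \ref{Angles}(2) shows that this is a $(k+1,0)$-system. This contradiction proves the claim.

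For a set $I$ of transverse entries, let $x_I$ minimize
\[\max_{t\in I}\,(d_t-d_t(y))+d_y^2/r,\]
and let $m_I$ be the minimum. We have $d(x_I,y)\le r$, and $x_I$ represents the unique minimizer of $\max_I b_t+d_y^2$ in the cone. Let $I$ be one of our groups. By (F2), applied to strict sublevel sets, deleting some $t$ from $I$ does not lower the minimum in the cone, and so does not change the minimizer. Thus $m_I\le-2\eta r$ implies that, for some $t\in I$,
\begin{equation}\label{Out}
d_t(x_{I\setminus t})\le d_t(y)-\eta r.
\end{equation}

Suppose that, for some $y$ and some entry $t$, the event \eqref{Out} has appreciable probability $\kappa$. The law of $(I\setminus t,t)$ is at most $\mm\,\sigma'\otimes\sigma$. Discard the values of $t$ whose probability is less than $\kappa/2$ times their $\sigma$-mass; this loses probability at most $\kappa/2$. By Fubini's theorem, for some fixed value of $I\setminus t$, the remaining values of $t$ satisfying \eqref{Out} have $\sigma$-mass at least $\kappa/(2\mm)$. So they have appreciable probability. By \eqref{Null}, the event $m_I\le-2\eta r$ therefore has negligible average probability.

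Summing over the groups, the average probability that some $m_I\le-2\eta r$ is at most $1/4$. This holds for all standard $\eta$, hence for an infinitesimal one. Outside that event, $\max_Ib_t+d_y^2\ge0$ on the cone, and convexity gives $\max_Ib_t\ge0$.
\end{proof}

Applying this to the groups in (S3) produces a tower of height $m$, so every $(k,m)$-system has $m\le n$.

\begin{proof}[Proof of Proposition \ref{Repro}]
Take a $(k,m)$-system $(\nu_y)$ at scale $r$ with $m$ largest. We will obtain a contradiction by constructing a $(k,m+1)$-system.

\smallskip\noindent\emph{Step 1: charts.}
A \emph{chart} $\chi$ is an $N$-tuple of frames. We write $o,p_i,q_i$ for the entries of the first frame and $t^l_v$ for the tree marks of the $l$-th. The latter are transverse by (S1) and (S2). Lemmas \ref{Access} and \ref{Balanced} give an accessible family of laws $\nu'_y\le\mm\nu_y^{\otimes N}$ on charts for which
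\begin{equation}\label{Few}
\text{for each $v$ and each $x$ in the cone, }b_{t_v^l}(x)<0\text{ for at most $n+1$ indices }l.
\end{equation}
We may assume that its moderate powers are accessible. Put
\[f=\sum_i(d_{p_i}+d_{q_i})+\frac1N\sum_{l,v}d_{t_v^l},\qquad \pi_\chi(x)=\big(d_{p_i}(o)-d_{p_i}(x)\big)_{i\le k}.\]
For $s\in Q=[0,r]^k$, let $\Delta(s)$ be obtained from $o$ by moving successively a distance $s_i$ toward $p_i$. Let $\Phi(s)=\Phi_\chi(s)$ minimize $f+d_{\Delta(s)}^2/r$. These definitions are equivariant, make sense for every listed tuple, and stay in the convex hull. By (F4), $\Phi$ is $O(1)$-Lipschitz. (When $k=0$, the space $\R^k$ is a point of measure $1$.)

Let $\chi$ be in the support of $\nu'_y$. By (S4) and \eqref{Few}, $f\ge f(y)-o(r)$ at distance $O(r)$ from $y$. Our description of moves in $P$ gives $f(\Delta(s))\le f(y)+o(r)$ and $\pi_\chi(\Delta(s))=s+o(r)$. As $f$ is $O(1)$-Lipschitz, it follows that $d(\Phi(s),\Delta(s))=o(r)$. So at $x=\Phi(s)$ all directional derivatives of $f$ are at least $-o(1)$. The derivative toward $p_i$ is at most $-1-\cos\angle_x(p_i,q_i)+o(1)$, whence $\angle_x(p_i,q_i)=\pi-o(1)$. By convexity, if $\varphi$ is $f$ or one of the functions $d_{p_i}+d_{q_i}$, then
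\begin{equation}\label{Slope}
\varphi(x)\le\varphi(x')+o(1)\,d(x,x')\qquad\text{for all }x\in\Phi(Q)\text{ and all }x'.
\end{equation}
Note that this holds at every scale.

\smallskip\noindent\emph{Step 2: graphs.}
The map $\pi_\chi\circ\Phi$ is within $o(r)$ of the identity. By Brouwer's theorem, its image contains a cube of side $r/2$. By (F5), it is $C$-bi-Lipschitz on a closed set $Q_\chi$ of measure at least $r^k/C$, with $C$ standard. Choose $Q_\chi$ as a function of the map $\pi_\chi\circ\Phi$ alone, taking $Q_\chi=Q$ for listed tuples which admit no such set. Put $G_\chi=\Phi(Q_\chi)$.

For each $y$, let $\pi_y$ be the map $\pi_\chi$ of one fixed chart in the support. For every other chart in the support, $\pi_y-\pi_\chi$ is $o(r)$ and $o(1)$-Lipschitz on $\Phi(Q)$. So $\pi_y\circ\Phi$ is $2C$-bi-Lipschitz on $Q_\chi$, with image in $[-r,2r]^k$. We say that $\chi$ \emph{covers} $a$ if $a=\pi_y(x)$ for some $x\in G_\chi$, and we denote this unique point by $x(\chi,a)$. If $\chi$ and $\chi'$ cover $a$, then $d(x(\chi,a),x(\chi',a))$ and $d(x(\chi,a),G_{\chi'})$ agree up to a standard factor. By Fubini's theorem, there are a standard $c_0>0$ and a set $A_y$ of measure at least $c_0r^k$, each point of which is covered with probability at least $c_0$.

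\smallskip\noindent\emph{Step 3: a new scale.}
Take $J$ and $F$ from Lemma \ref{Interior} with $M=\lceil r\rceil$, so that $J$ is moderate. Use a rule $\cR$ which makes $J+3$ independent charts $\chi_0,\dots,\chi_J,\chi',\chi''$ accessible. For any listed tuple and any $s\in Q$, put
\[H(s)=\big\{F(h_1,\dots,h_J):\ |h_i-\lambda(d(\Phi_{\chi_0}(s),G_{\chi_i}))|\le C_1\text{ for all }i\big\},\]
where $C_1$ is a large standard number. Put $Q_h=\{s:h\in H(s)\}$. Since $|H(s)|\le(2C_1+1)^J$, we have $\sum_h\operatorname{vol}Q_h\le\mm r^k$.

For $a\in A_y$, apply Lemma \ref{Scale} to the law of $x(\chi,a)$ given that $\chi$ covers $a$. This gives $c(a)$ and $h(a)$, with $2^{h(a)}=O(r)$. We say that $(\chi_0,\dots,\chi_J)$ \emph{succeeds at $a$} if $\chi_0$ covers $a$, the point $x(\chi_0,a)$ is within $2^{h(a)+1}$ of $c(a)$, and its parameter in $Q_{\chi_0}$ belongs to $Q_{h(a)}$. By Step 2, success has probability at least some appreciable $\kappa$.

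Let $K$ be a half-open cube of the grid $2^h\Z^k$, and let $w(y,K)$ be the measure of $\{a\in K\cap A_y:h(a)=h\}$. Suppose that it is positive, and let $W$ be the measure of the part of this set on which there is success. The expectation of $W$ on the event $W\ge\kappa w(y,K)/2$ is at least $\kappa w(y,K)/2$. So this set contains a point $a_K$ such that, with probability at least $\kappa/2$, there is success at $a_K$ and $W\ge\kappa w(y,K)/2$.

In that event, the corresponding parameters form a subset of $Q_h$ of diameter $O(2^h)$ and of measure comparable to $W$. Hence there is a cube $K'$ of the grid $2^h\Z^k$, with least corner $s_{K'}\in Q$, such that
\begin{equation}\label{Hit}
\operatorname{vol}(K'\cap Q_h)\ge\kappa'w(y,K)\quad\text{and}\quad d(\Phi_{\chi_0}(s_{K'}),c(a_K))=O(2^h).
\end{equation}
Here $\kappa'$ is a fixed appreciable number.

For $h\ge0$ and $\tau>0$, define a rule $\cR_{h,\tau}$ as follows. For each tuple in $\cR(z)$ and each cube $K'$ with $\operatorname{vol}(K'\cap Q_h)\ge\kappa'\tau$, it lists $(\Phi_{\chi_0}(s_{K'}),\chi',\chi'')$. Let $Y_{h,\tau}$ be the set of pairs $(y,K)$ with $K$ of side $2^h$ and $w(y,K)\ge\tau$. Then
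\[\sum_h\int_0^\infty\mathbf E|\cR_{h,\tau}(z)|\,d\tau\le\mm r^k|Y|,\qquad
\sum_h\int_0^\infty|Y_{h,\tau}|\,d\tau\ge c_0r^k|Y|.\]
We may therefore fix $h$ and $\tau$ with $Y_{h,\tau}$ nonempty and $\mathbf E|\cR_{h,\tau}(z)|\le\mm|Y_{h,\tau}|$. Put $\rho=2^h$. Keep the pairs whose cube lies in the most frequent class modulo $N\rho\Z^k$, and let $Y'$ be the set of their points $y'=c(a_K)$. Since $\pi_y(y')=a_K$, these points are at mutual distances $\gg\rho$. By \eqref{Hit}, for each $y'$ the rule lists a base point within $O(\rho)$ of $y'$ with appreciable probability.

If $\rho=O(1)$, list instead all $g\in\Gamma$ with $gx_0$ within a large standard distance of a listed base point. Then $\sum\psi\le\mm|Y'|$ and $\sum\psi^2\ge|Y'|/\mm$, and $\psi$ is supported in $\Gamma_{R+O(1)}$. This contradicts the choice of $\mu$. So $\rho$ is infinite.

By Lemma \ref{Scale}(2), with appreciable probability $\chi'$ and $\chi''$ both cover $a_K$, at points at least $\rho/8$ apart. Conditioning on this as well, we obtain an accessible family over $Y'$ at scale $\rho$.

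\smallskip\noindent\emph{Step 4: a new apex.}
By \eqref{Slope}, the new base points lie in the set $P$ of the cone $Z(y',\rho)$. Use Lemma \ref{Access}(2) to replace $y'$ by their barycenter, which is again in $P$, and the base point $o$ by its estimate. Next move $y'$ by $O(\rho)$ toward suitable $p_i$ or $q_i$ until $\pi_y(y')=a_K+o(\rho)$. Make the same moves on $o$, guessing their lengths to within $\rho/N$. Now (S4) holds at scale $\rho$.

Guess $\chi\in\{\chi',\chi''\}$ such that $D=d(y',x(\chi,a_K))\ge\rho/16$. Its law is at most $\mm\nu_y^{\otimes N}$. Let $D_0=d(o,G_\chi)$, and let $s_0\in Q_\chi$ be the lexicographically least parameter attaining this distance. Then $D_0+\rho=O(D)$, and by Step 2 the parameter of $x(\chi,a_K)$ is within $O(D_0+\rho)$ of $s_0$. Guessing it to within $(D_0+\rho)/N$, we obtain $x\in\Phi_\chi(Q)$ with
\[d(o,x)=(1+o(1))D,\qquad \pi_\chi(x)=\pi_\chi(o)+o(D).\]
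Adjoin the point $u$ at distance $\rho/20$ from $o$ on $[o,x]$. By \eqref{Slope}, each of $f,d_{p_i},d_{q_i}$ increases by at most $o(D)$ from $o$ to $x$. By convexity, each increases by at most $o(\rho)$ from $o$ to $u$. With (S4), this gives $b_{p_i}(u)=b_{q_i}(u)=0$ in $Z(y',\rho)$, and
\[\frac1N\sum_{l,v}\big(d_{t_v^l}(u)-d_{t_v^l}(y')\big)\le o(\rho).\]

Applying Lemma \ref{Balanced} at scale $\rho$, we may assume \eqref{Few} in this cone too. The negative terms above then contribute $o(\rho)$, and hence so do the positive ones. We can thus guess $n+2$ indices $l$ for which $b_{t^l_v}(u)\le0$ for all $v$.

Form a $(k,m+1)$-frame from $o$, the $p_i,q_i$ of $\chi$, the root $u$, and the trees of marks with these $n+2$ indices. Then zoom. Observation \ref{Angles}(2) gives (S1) for pairs involving $u$, and the rest of (S1) and (S2) is inherited. Condition (S3) holds because the law of $\chi$ is at most $\mm\nu_y^{\otimes N}$ and there are only a moderate number of choices of indices. We have constructed a $(k,m+1)$-system, a contradiction.
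\end{proof}

\section{Main argument}

We work in the real space $\ell^2(\Gamma)$, since taking absolute values does not increase displacement. The first lemma confines an almost invariant vector to a ball. Its last step is the usual localization argument for Yu's property A; compare \cite{BNSWW}.

\begin{lemma}[Localization]\label{Local}
There is $C$ with the following property. Let $L\ge1$ and $0<\ep\le1$, and suppose that each element of $T\subset\Gamma_L$ moves a unit vector $\xi$ by at most $\ep$. Put $R=C(L/\ep)^2$. Then $T$ moves some unit vector supported in $\Gamma_R$ by at most $2|T|^{1/2}\ep$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ such that $\Gamma x_0$ is $\Lambda/2$-dense. For $u\in X$, let $\phi(u)\in\ell^2(\Gamma)$ be the unit vector proportional to $h\mapsto\max(0,\Lambda-d(u,hx_0))$. The map $\phi$ is Lipschitz. Let $\vartheta$ equal $\pi/2$ on $[0,R/2]$, vanish on $[R,\infty)$, and be linear in between.

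Given $x\in X$, run the following Markov chain on $\Gamma$ from the identity. At $h$, with $t=d(hx_0,x)$, stop with probability $\sin^2\vartheta(t)$. Otherwise, let $u$ be the point at distance $2\Lambda$ from $hx_0$ toward $x$, and choose the next state with law $\phi(u)^2$. Each step reduces $t$ by at least $\Lambda$, and the chain stops within $R$ of $x$. Let $\eta_x\in\ell^2(\Gamma)$ be the square root of the law of the final state.

Let $d(x,x')\le L$. By convexity of the metric, the square roots of the two transition laws at $h$ differ in norm by $O(L/\max(t,R))$. Let $a(h)$ be the inner product of the square roots of the two laws of whole trajectories from $h$. Conditioning on the first step gives
\[1-a(h)\le O\big(L^2/\max(t,R)^2\big)+\max_{h'}\,(1-a(h')),\]
where $d(h'x_0,x)\le t-\Lambda$. Summing, $1-a(1)=O(L^2/R)$. By the Cauchy--Schwarz inequality $\langle\eta_x,\eta_{x'}\rangle\ge a(1)$, so $\|\eta_x-\eta_{x'}\|\le\ep$ if $C$ is large.

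Put $\xi_h(g)=\xi(g)\eta_{g^{-1}x_0}(h)$. Then $\sum_h\|\xi_h\|^2=1$, and $\sum_h\|s\xi_h-\xi_h\|^2\le4\ep^2$ for $s\in T$. So some nonzero $\xi_h$, once normalized, has the required displacement. It is supported in $\Gamma_Rh^{-1}$, and we translate it on the right.
\end{proof}

In the next two statements $R$ is infinite, and moderate and negligible refer to $R$ as before.

\begin{lemma}[Smoothing]\label{Smooth}
There is a moderate integer $M$ with the following property. For each unit vector $\xi$ supported in $\Gamma_{R'}$, with $1\le R'\le2R$, there are a unit vector $\xi'$ supported in $\Gamma_{R'+O(1)}$ and an operator $U$ of Hilbert--Schmidt norm at most $M$ such that, for all $g$,
\[\|gU-Ug\|\le M\|g\xi-\xi\|,\qquad\|g\xi'-\xi'-U(g\xi-\xi)\|\le M\|g\xi-\xi\|^2.\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{Repro} to $\mu=\xi^2$, obtaining $N,\cR,\psi$, and put $E=E_j(2R)$. For $y\in\Gamma$ let
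\[\Psi_y(\eta)=\sum_{z:\,y\in\cR(z)}\ \prod_{i=1}^N\eta(z_i)^2 .\]
This is the squared norm of a projection of $\eta^{\otimes N}$. So on the unit ball it takes values in $[0,1]$, and its first two derivatives have norms at most $2N$ and $4N^2$. Also $\Psi_y(\xi)=\psi(y)$ and $\Psi_{gy}(g\eta)=\Psi_y(\eta)$. Put $\xi'=\psi^3/\|\psi^3\|$, and let the row of $U$ indexed by $y$ be the derivative of $\Psi_y^3$ at $\xi$, divided by $\|\psi^3\|$. The rows of $gUg^{-1}$ are the corresponding derivatives at $g\xi$.

Write $\delta=\|g\xi-\xi\|$, $a=\psi(y)$ and $b=\psi(g^{-1}y)$, so that $|a-b|\le2N\delta$. The derivative of $\Psi_y^3$ at $\xi$ has norm at most $6Na$, and differs from that at $g\xi$ by at most $24N^2\delta(a+b)$. From $b^3-a^3-3a^2(b-a)=(b-a)^2(b+2a)$, the first order Taylor remainder is at most $14N^2\delta^2(a+b)$. Summing squares over $y$, all three claims hold with constant $48N^2\|\psi\|/\|\psi^3\|$. Finally, Jensen's inequality with weights $\psi$ gives $\sum\psi^6\ge E^{-5}\sum\psi\ge E^{-5}\sum\psi^2$. So $M=48E^5$ suffices.
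\end{proof}

Iterating the smoothing contracts all but a bounded number of directions, as in Ma\~n\'e's work on the dimension of attractors \cite{Ma}. Commutators take care of the rest.

\begin{proposition}[Commutators move less]\label{Gain}
Let $\ep>0$ be negligible. Suppose that a finite lawless set $T$ moves a unit vector $\xi$ supported in $\Gamma_R$ by at most $\ep$. Then some finite lawless set moves a unit vector supported in $\Gamma_{2R}$ by at most $\ep/4$.
\end{proposition}

\begin{proof}
Take $\ell$ from Lemma \ref{Escape}, and put $D=4M^2$ and $\gamma=1/(8\ell^3)$. Choose an infinite moderate integer $K\ge M$ such that any $K$ operators of norm at most $1$ on $\R^D$ include two within $\gamma/(4\ell)$ of each other.

Apply Lemma \ref{Smooth} $K$ times in succession. We obtain $\xi'$, supported in $\Gamma_{2R}$, and $U=U_K\cdots U_1$. Put $c(g)=g\xi'-\xi'$ and $\delta=\|g\xi-\xi\|$. Each step multiplies displacements by at most $3M$, so
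\[\|c(g)\|\le(3M)^K\delta,\qquad\|gU-Ug\|\le\mm\delta,\qquad\|c(g)-U(g\xi-\xi)\|\le\mm\delta^2.\]

The $D$-th exterior power of each $U_i$ has norm at most $(M^2/D)^{D/2}=2^{-D}$. Hence the $D$-th singular value of $U$ is at most $2^{-K}$. So the spectrum of $H=UU^*$ misses an open subinterval of $(4^{-K},2\cdot4^{-K})$ of length $4^{-K}/D$. Let $\Pi$ be the spectral projection above this gap. It has rank less than $D$, and $\|(1-\Pi)U\|\le2^{1-K}$. For $B=(1-\Pi)g\Pi$, the gap gives
\[4^{-K}D^{-1}\|B\|\le\|BH\|-\|HB\|\le\|gH-Hg\|\le\mm\delta.\]
Thus, for $g\in T^m$ with $m$ moderate,
\begin{equation}\label{Tail}
\|(1-\Pi)g\Pi\|\text{ is negligible},\qquad\|(1-\Pi)c(g)\|\le2^{2-K}m\ep.
\end{equation}

Put $\theta(g)=\|(g-1)\Pi\|$. Both $\theta$ and $\|c\|$ are symmetric and subadditive. Among elements of moderate length, conjugation changes $\theta$ negligibly. For such elements, the identity $gh-hg=(g-1)(h-1)-(h-1)(g-1)$ gives
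\begin{align*}
\theta([g,h])&\le2\theta(g)\theta(h)+\text{negligible},\\
\|c([g,h])\|&\le\theta(g)\|c(h)\|+\theta(h)\|c(g)\|+2\|(1-\Pi)c(g)\|+2\|(1-\Pi)c(h)\|.
\end{align*}

Considering the operators $\Pi g\Pi$, we see that $I=\{g\in T^{2\ell K}:\theta(g)\le\gamma/(3\ell)\}$ satisfies the hypothesis of Lemma \ref{Escape}(2). This gives a lawless set $T_0$ on which $\theta\le\gamma$. Put $T_{s+1}=[T_s^\ell,T_s^\ell]^\ell$. All these sets are lawless, and $T_s\subset T^{m_s}$ with $m_s=(4\ell^2)^{s+1}K$. Let $\theta_s$ and $c_s$ be the maxima of $\theta$ and $\|c\|$ on $T_s$. For $s\le K$ we have $\theta_{s+1}\le2\ell^3\theta_s^2+\text{negligible}$. By induction $4\ell^3\theta_s\le2^{-2^s}$, and then \eqref{Tail} gives
\[c_{s+1}\le2^{-2^s}c_s+2^{2-K}m_{s+1}\ep.\]
Take $s=\lceil2\log_2K\rceil+1$. Then $m_s=K^{O(1)}$, and
\[c_s\le\big(2^{-K^2}(3M)^Km_0+2^{2-K}s\,m_s\big)\ep\le\ep/4.\qedhere\]
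\end{proof}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that the theorem fails. Then there are an internal finite set $S$, satisfying neither (1) nor (2) for any standard $j$, and a unit vector which $S$ moves by at most $\ep$, where $0<\ep<1/E_j(L(S))$ for all standard $j$. After conjugating, $S\subset\Gamma_L$ with $1\le L\le L(S)+O(1)$.

By Lemma \ref{TameCase}, $\langle S\rangle$ is not tame. By Proposition \ref{Law}, it contains a lawless set $T$ of standard cardinality, whose elements have standard length in $S$. By Lemma \ref{Local}, $T$ moves a unit vector supported in $\Gamma_{R_0}$ by at most $\ep_0$, where $R_0$ and $\ep_0$ are standard multiples of $(L/\ep)^2$ and $\ep$.

For every internal integer $i\ge0$, put $R'=2^iR_0$ and $\ep'=4^{-i}\ep_0$. Then $R'=O(L^2/\ep'^2)$, so
\[\log^*R'\le\max\big(\log^*L,\ \log^*(1/\ep')\big)+O(1).\]
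Hence $\ep'$ is negligible with respect to $R'$. By Proposition \ref{Gain} and internal induction, for every $i$ some lawless set $T'$ moves a unit vector $\xi$ supported in $\Gamma_{R'}$ by at most $\ep'$.

Choose $i$ with $4\ep'R'<\ep_1$. Push the measure $\xi^2$ forward to the orbit of $x_0$. An element of $T'$ changes it by at most $\ep'$ in total variation, and the union of the two supports has diameter at most $4R'$. By (F3), $T'$ moves its barycenter by less than $\ep_1$. By (F1), $T'$ generates a group of order at most $e$. This group is tame, so $T'$ is not lawless, a contradiction.
\end{proof}

\begin{remark}\label{Loss}
The function $\log^*$ enters the proof only through Lemma \ref{Interior}. For differentially private interior point algorithms, a loss of this kind is known to be unavoidable \cite{BNSV}. A version of Proposition \ref{Repro} with a constant in place of $E_j(R)$ would, by the argument of this section, give a constant bound in Corollary \ref{Growth}.
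\end{remark}

\begin{proof}[Proof of Corollary \ref{Growth}]
We may take $j$ large. In case (2), $\omega(S)\ge2^{1/j}\ge1+1/E_j(L(S))$. In case (3), let $q>\omega(S)$. The function equal to $q^{-|g|_S}$ on $\langle S\rangle$ and to $0$ elsewhere lies in $\ell^2(\Gamma)$, and $S$ moves it by at most $q-1$ times its norm. So $q-1\ge1/E_j(L(S))$. The last claim holds because $E_j$ is nondecreasing and eventually smaller than each iterate of the logarithm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Manifold}]
We rule out case (2). Let $G=\langle S\rangle$ contain and commensurate a free abelian group $A$, acting cocompactly on a flat $\mathcal F$. Each flat $g\mathcal F$, for $g\in G$, is described by a parallel normal vector field along $\mathcal F$. These fields have finite $A$-orbits and span a finite dimensional space, on which $A$ acts linearly. So a subgroup of finite index in $A$ stabilizes every $g\mathcal F$. The subgroup $G_0$ of $G$ stabilizing all these flats is normal and acts properly on $\mathcal F$, so it is commensurable with $A$. The orthogonal group $\alpha(G)$ therefore preserves the translation lattice of $\beta(G_0)$, and so it is finite.
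\end{proof}

\end{document}
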